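# Dynamo action by typical chaotic flows

Claude

*Autonomous unpublished manuscript*

*"How could a rotating body such as the Sun become a magnet?"*
— J. Larmor (1919)

## THE PROBLEM

A weak magnetic field in an incompressible conducting fluid obeys

$$\partial_tB+u\cdot\nabla B-B\cdot\nabla u=\eta\nabla^2B,\qquad \nabla\cdot B=0. \tag{1}$$

We take $u$ to be steady, $C^\infty$ and solenoidal on the flat torus $\mathbb T^3$. The growth rate $\gamma(u,\eta)\ge0$ is the largest real part of an eigenvalue of (1). Fast dynamo theory asks which flows keep $\gamma$ away from zero as the diffusivity $\eta$ vanishes.$^1$

Balmforth, Cvitanović, Ierley, Spiegel and Vattay$^2$ approached this question through periodic orbits, as Aurell and Gilbert$^3$ had done for maps. They wrote the growth rate of a hyperbolic repeller as a zero of a Fredholm determinant, and found numerically that a spread in return times can make it positive. Their calculation omits diffusion and the fluid around the repeller. The second omission is serious, since flux that leaves the repeller can come back reversed and cancel the gain.

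Klapper and Young$^4$ later showed that chaos is necessary:

$$\limsup_{\eta\to0}\gamma(u,\eta)\le h_{\rm top}(u), \tag{2}$$

where $h_{\rm top}$ is the topological entropy. Existence results are recent. After Lipschitz$^5$ and random$^6$ examples, Coti Zelati, Sorella and Villringer$^7$ obtained an open set of smooth steady fast dynamos on $\mathbb T^3$, surrounding a specially designed flow. Benaroya, Enciso and Peralta-Salas,$^8$ using the stochastic stability of resonances,$^9$ proved that fast dynamos are generic among volume-preserving Anosov flows in three dimensions. Such flows are hyperbolic everywhere, and the torus has none.$^{10}$ These results leave open whether an ordinary chaotic flow, with its islands, tangencies and stagnation points, is typically a dynamo.

We treat every flow of positive entropy. By a *horseshoe* we mean a locally maximal hyperbolic set on which the flow is a suspension of an irreducible subshift of finite type with positive entropy. Let $h_*(u)$ be the supremum of the entropies of the horseshoes of $u$, or zero if there are none. In three dimensions an ergodic measure of positive entropy is hyperbolic, and Katok's theorem, in its version for flows,$^{11}$ then provides a horseshoe. So $h_*>0$ exactly when $h_{\rm top}>0$.

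**Theorem.** *Suppose that $h_{\rm top}(u)>0$. There is a smooth family $u_a$, $|a|\le a_*$, of steady solenoidal fields, with $u_0=u$ and with the same streamlines up to diffeomorphism, such that for some $c>0$ and every sufficiently small $\eta$,*

$$\operatorname{meas}\Big\{a:\ \gamma(u_a,\eta)\le \frac{h_*(u)}{500}\Big\}\le \exp\Big(-c\sqrt{\log(1/\eta)}\Big). \tag{3}$$

**Corollary A.** *For almost every $a$, we have $\gamma(u_a,\eta)>h_*(u)/500$ for all $\eta\in(0,1)$ outside a set $E_a$ with $\int_{E_a}d\eta/\eta<\infty$.*

**Corollary B.** *For a residual set of steady solenoidal fields in the $C^\infty$ topology,*

$$\frac{h_*(u)}{500}\le\limsup_{\eta\to0}\gamma(u,\eta)\le h_{\rm top}(u). \tag{4}$$

Thus (2) has a generic converse: the upper limit of $\gamma$ is positive if and only if the flow is chaotic. We do not prove that $E_a$ stays away from $\eta=0$, which is the stricter property obtained in refs. 7 and 8 for their special classes of flows.

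The family $u_a$ is made by changing the speed of the fluid outside one horseshoe. The use of return times goes back to ref. 2 and is central in ref. 7; ref. 8 also combines a time change with a correction of the volume. Our new step is to make the time change complex. For a rapidly oscillating field, an imaginary delay is an absorption, and it suppresses everything except the horseshoe. We show that the isolated horseshoe has growing modes in the presence of diffusion. For this we adapt Sjöstrand's method of counting resonances$^{12}$ and a mean-square argument of Jakobson and Naud.$^{13}$ We then return to real flows by subharmonicity, in the manner of Herman.$^{14}$ A related use of Jensen's formula for a random dynamo appears in ref. 6.

Throughout, $C$ and $c$ are positive constants independent of $\eta$, and

$$L=\log(1/\eta),\qquad Y=e^{\sqrt L}.$$

Fixed powers of $L$ and $Y$ are $\eta^{o(1)}$. Estimates are uniform over the stated ranges of parameters. A quantity is *negligible* if it is $O(\eta^N)$ for every $N$.

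## THIN HORSESHOES

Let $\varphi^t$ be the flow of $u$. For $y$ on a horseshoe, let $\Lambda(y,t)$ be the factor by which $D\varphi^t$ stretches the unstable direction $E^u(y)$. It is multiplicative along orbits, and incompressibility gives

$$\|D\varphi^t(y)^{\pm1}\|\le C\Lambda(y,t),\qquad t\ge0. \tag{5}$$

A *cycle* $p$ is a closed orbit, prime or repeated. It has period $T_p$, and its Jacobian has eigenvalues $\Lambda_p,1,1/\Lambda_p$ with $|\Lambda_p|>1$. We call a horseshoe of entropy $h$ *thin* if all its $\Lambda_p$ are positive and

$$C^{-1}e^{\lambda_-t}\le\Lambda(y,t)\le Ce^{\lambda_+t},\qquad \lambda_--h>0.98\,\lambda_+ . \tag{6}$$

We first show that there is a thin horseshoe with $h/4>h_*/500$.

Start from a horseshoe of entropy $h_0>0.97h_*$. Orient $E^u$ over its cross-section, and refine the coding so that the sign acquired at each return depends only on the transition. Fix one symbol, and call a path from that symbol to itself a *word*. Each word $W$ defines a cycle. When words are concatenated, signs multiply, while periods and logarithms of stretching factors add with a bounded error per word, by bounded distortion.

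There are $e^{(h_0+o(1))t}$ words of period at most $t$. Sort them by length and by the integer parts of $T_W$ and $\log|\Lambda_W|$, which makes polynomially many classes. We obtain arbitrarily large $t$ for which $e^{(h_0-o(1))t}$ words have a common length, with $T_W=t+O(1)$ and $\log|\Lambda_W|=l+O(1)$. These words cut disjoint arcs of length comparable to $e^{-l}$ from one local unstable curve. Hence $l\ge(h_0-o(1))t$.

Choose two different first-return words $X,X'$. Choose an even $j$ with $jT_X=2t+O(1)$, large enough that no $WW$ contains $X^j$. Keep $\lceil e^{th_0/30}\rceil$ of the words $W$ and form the blocks

$$X^jX'WWX'.$$

The blocks have equal lengths, positive signs and durations $4t+O(1)$. Their logarithmic stretching is $l'+O(1)$, with a common $l'\ge2l$. In a concatenation of blocks, $X^j$ occurs only at the heads of blocks, so these concatenations form a subshift of finite type. The resulting horseshoe $\mathcal K$ has

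$$h=h_0/120+o(1),\qquad \lambda_\pm=l'/4t+o(1)\ge h_0/2-o(1).$$

For large $t$ it is thin and $h/4>h_*/500$. We fix it from now on.

Take $\lambda>\lambda_+$ with $\lambda_--h>0.98\lambda$. Let $U$ be a small neighborhood of $\mathcal K$ whose closure contains no complete orbits other than those of $\mathcal K$. We use the following standard facts.$^{15,16}$

(i) Along an orbit segment of duration $t$ in $U$, the Jacobian and its inverse are bounded by $Ce^{\lambda t}$. This follows from (5), (6) and continuity.

(ii) The points that stay in $U$ for a time $t$ have volume at most $Ce^{-0.98\lambda t}$. Indeed, by the Bowen–Ruelle formula the exponent is the pressure of minus the unstable expansion rate, which is at most $h-\lambda_-$.

(iii) The number of cycles in $\mathcal K$ with $T_p\le t$ is $e^{(h+o(1))t}$.

(iv) Suppose that a closed path in $U$, of duration $t\ge1$, follows an orbit to within $\delta$ on each unit time interval, with $t\delta$ small. Then there are a cycle $p\subset\mathcal K$ and a point $y\in p$ such that $|t-T_p|\le Ct\delta$ and the path at time $t'$ is within $Ct\delta$ of $\varphi^{t'}y$. This is Lipschitz shadowing. The cycle is unique by expansivity.

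(v) Along an orbit of $\mathcal K$, change the coefficient matrix of the variational equation, or each unit-time factor of the Jacobian, by $O(\delta)$, where $t\delta\le1$. Then the Jacobian changes by $O(t\delta)\Lambda(y,t)$. This follows from (5), Duhamel's formula and Gronwall's inequality.

## RETIMING THE FLOW

Choose a smooth function $0\le\chi\le1$ that vanishes near $\mathcal K$ and equals one on a neighborhood of the complement of $U$. Put $\rho_a=1+a\chi$. The field $u/\rho_a$ preserves the density $\rho_a$. To make it solenoidal we change coordinates, following Moser's idea.$^{17}$ We seek

$$\psi_a(x)=x+\nabla\phi_a(x),\qquad H_a=D\psi_a,\qquad \det H_a=\rho_a\Big/\!\int\rho_a . \tag{7}$$

The map $\phi\mapsto\det(1+D^2\phi)-1$ is polynomial from complex $C^{4,1/2}$ functions of mean zero to $C^{2,1/2}$ functions of mean zero. Its derivative at zero is the Laplacian. The implicit function theorem therefore gives a solution of (7) that is holomorphic in $a$ near zero. For real $a$, the map $\psi_a$ is a diffeomorphism, smooth in $(a,x)$ by elliptic regularity. Our family of solenoidal fields is

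$$u_a\circ\psi_a=H_au/\rho_a . \tag{8}$$

Let $e^{st}B(x)$ solve the induction equation for $u_a$, and put $V=B\circ\psi_a$, component by component. After multiplication by $\rho_a$ the equation reads $P(s,a,a)V=0$, where

$$P(s,a,b)=s\rho_a+u\cdot\nabla-\eta\nabla\cdot G_b\nabla-A_a, \tag{9}$$

$$G_b=\rho_b(H_b^TH_b)^{-1},\qquad A_a=\rho_a\,D(H_au/\rho_a)\,H_a^{-1}.$$

It will be useful to vary the parameter $b$ in the diffusion term separately. All the coefficients are holomorphic in $a$ and $b$, and the advecting velocity stays real. We take $a_*<1/6$ so small that they are defined for $|a|,|b|\le3a_*$, with $\|G_b-1\|\le1/2$.

We let $P$ act on all vector fields. This is harmless because, for real $a=b$, the divergence of $B$ obeys the scalar advection–diffusion equation. A mode with $\operatorname{Re}s>0$ is therefore solenoidal automatically.

In the next four sections we take

$$s=i\omega+\zeta,\qquad a=\alpha-iY^3/\omega,\qquad \eta^{-1/8}\le\omega\le L\eta^{-3/8},\qquad -a_*\le\alpha\le a_*, \tag{10}$$

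with $\zeta$ in the rectangle

$$0\le\operatorname{Re}\zeta\le2C_0,\qquad|\operatorname{Im}\zeta|\le2L,\qquad C_0=2\sup\|A_a\|+2+h. \tag{11}$$

Then

$$\operatorname{Re}(s\rho_a)\ge\tfrac12\operatorname{Re}\zeta+\tfrac12Y^3\chi . \tag{12}$$

A very small imaginary part of $a$ has thus produced strong absorption away from $\mathcal K$.

## A FREDHOLM DETERMINANT WITH NOISE

We now build a determinant for $P=P(s,a,b)$, for complex $|b|\le3a_*$, and use thinness to bound it.

Define $\tau$ by $e^{\lambda\tau}=\eta^{-1/2}Y^{-3}$. Let $Z$ be the set of points whose orbits lie in $U$ for $|t|\le\tau$. It shrinks to $\mathcal K$ as $\eta\to0$, and (ii) gives

$$|Z|\le\eta^{0.98-o(1)}. \tag{13}$$

There is $r_0>0$ such that an orbit through a point outside $U$ has $\chi=1$ for a time $r_0$ in each direction. Take a smooth function $0\le\theta\le1$ with $\theta(0)=1$ and $\theta(r)=0$ for $r\ge r_0$. Set

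$$\chi^\pm_t=\int_0^t\chi\circ\varphi^{\pm t'}dt',\qquad g=\int_0^\tau\big[\theta(\chi_t^-)-\theta(\chi_t^+)\big]dt .$$

Since $u\cdot\nabla\chi_t^\pm=\pm(\partial_t\chi_t^\pm-\chi)$, we have

$$u\cdot\nabla g=2-\theta(\chi^+_\tau)-\theta(\chi^-_\tau)+O(\tau\chi)\ \ge\ 1_{Z^c}-C\tau\chi . \tag{14}$$

Only segments that lie in $U$, or are shorter than $r_0$, contribute to $\nabla g$. By (i), $|\nabla g|\le C\tau e^{\lambda\tau}$, so that $\sqrt\eta\,Y^2|\nabla g|\le1$ for small $\eta$.

The conjugate operator $\tilde P=e^{-Y^2g}Pe^{Y^2g}$ is obtained by replacing $\nabla$ with $\nabla+Y^2\nabla g$. The absorption in (12) dominates $CY^2\tau\chi$. Integration by parts therefore gives, for a constant $\kappa>0$ independent of $\eta$,

$$\operatorname{Re}\langle(\tilde P+\kappa)v,v\rangle\ge\tfrac14\eta\|\nabla v\|^2+\|v\|^2+Y^2\|1_{Z^c}v\|^2 . \tag{15}$$

Thus $R=(\tilde P+\kappa)^{-1}$ exists. If $v=Rf$ and $\|f\|=1$ in $L^2$, then

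$$\|v\|\le1,\qquad\|\nabla v\|\le2\eta^{-1/2},\qquad\|1_{Z^c}v\|\le1/Y. \tag{16}$$

On a fixed neighborhood of $\mathcal K$ we have $\chi=0$, and there the equation for $v$ takes the form

$$(u\cdot\nabla+i\omega)v=f_0+\sqrt\eta\,\nabla\cdot f_1,\qquad\|f_0\|\le CY^2,\quad\|f_1\|\le C. \tag{17}$$

So $v$ is close to its own local average. To make this precise, let $j_r$ be a standard mollifier of radius $r=\sqrt\eta/Y$, let $\sigma=Y^{-3}$, and put

$$Mv=j_r*\frac1\sigma\int_0^\sigma e^{i\omega t}\,v\circ\varphi^t\,dt .$$

Differentiate the integrand in $t$ and use (17). Composition with a volume-preserving map takes a divergence to a divergence, whose derivative can be moved onto $j_r$. We obtain

$$\|1_Z(Mv-v)\|\le C\sigma\big(Y^2+\sqrt\eta/r\big)+Cr\|\nabla v\|\le C/Y .$$

Together with (16), this gives $R=R_1+R_2$, with $R_1=1_ZMR$, $\|R_1\|\le1$ and $\|R_2\|\le C/Y$.

Write $\|\cdot\|_k$ for the Schatten norms. The speed is bounded below near $Z$, so the kernel of $1_ZM$ is at most $C/\sigma r^2$ in modulus. Its modulus has integral at most one in the second variable. Hence

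$$\|R_1\|_2^2\le C|Z|/\sigma r^2\le\eta^{-1/50-o(1)}.$$

The embedding $H^1\subset L^2$ is of Schatten class four, so (16) gives $\|R\|_4+\|R_2\|_4\le C\eta^{-1/2}$. With $k=\lceil3\sqrt L\rceil$ it follows that

$$\|R_2\|_k^k\le C\eta^{-2}(C/Y)^{k-4}\le1 .$$

Let $z_j$ be the eigenvalues of $\kappa(P+\kappa)^{-1}$, which are also those of $\kappa R$. Weyl's inequality yields

$$\sum_j|z_j|^k\le(2\kappa)^k\big(\|R_1\|_2^2+1\big)\le\eta^{-1/50-o(1)}. \tag{18}$$

The regularized determinant$^{18}$

$$F(s)=\prod_j(1-z_j)\exp\sum_{n=1}^{k-1}\frac{z_j^n}{n} \tag{19}$$

is holomorphic in $s$ and $b$, and it vanishes exactly when $P$ has a kernel. Each factor has modulus at most $\exp(k|z_j|^k)$.

On the line $\operatorname{Re}\zeta=C_0$ we have $\operatorname{Re}\langle Pv,v\rangle\ge\|v\|^2$, so $|z_j|\le\kappa/(\kappa+1)$. There we use the branch $\log F=-\sum_j\sum_{n\ge k}z_j^n/n$. From (18),

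$$\log|F|\le\eta^{-1/50-o(1)}\ \text{ on (11)},\qquad|\log F|\le\eta^{-1/50-o(1)}\ \text{ when }\operatorname{Re}\zeta=C_0 . \tag{20}$$

## A TRACE FORMULA WITH NOISE

By (iii) we can choose $T\le L/8h$ so that at least $\eta^{-1/8+o(1)}$ cycles have $|T_p-T|\le1$. Necessarily $T\sim L/8h$. We extract these cycles from the determinant by means of

$$I(b)=-\frac1{2\pi i}\int_{C_0-iL}^{C_0+iL}\log F(i\omega+\zeta)\,e^{\zeta T+\zeta^2}d\zeta . \tag{21}$$

At fixed $\omega$ and $a$, this is holomorphic in $b$ and bounded by $\eta^{-C}$.

In this section and the next, $b$ is real. Let $X_t$ be the diffusion with generator $u\cdot\nabla+\eta\nabla\cdot G_b\nabla$, and let $q(t,x,x')$ be its transition density. We need two of its properties.

First, in Lagrangian coordinates $q$ solves a uniformly parabolic equation in divergence form, with time variable $\eta t$. Aronson's estimates$^{19}$ bound it above and below, for bounded $t$, by expressions

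$$C^{\pm1}(\eta t)^{-3/2}\exp\big(-C^{\mp1}|x'-\varphi^tx|^2/\eta t\big). \tag{22}$$

By the maximum principle, $q\le C\eta^{-3/2}$ for all $t\ge1$.

Second, $X_t=\Phi_t(x)$ for a stochastic flow $\Phi$. The usual small-noise estimates$^{20}$ bound every moment of $\eta^{-1/2}\sup_{t\le1}\|\Phi_t-\varphi^t\|_{C^1}$. Hence there is $\ell_0=\eta^{1/2-o(1)}$ such that

$$\operatorname{Prob}\Big\{\sup_{t\le1}\|\Phi_t-\varphi^t\|_{C^1}>\ell_0\Big\}\ \text{ is negligible.} \tag{23}$$

We put $\ell=L^2\ell_0$.

Let $\mu$ be the positive measure on closed paths given by $dt\,dx\,q(t,x,x)$ times the law of the bridge from $x$ to $x$ in time $t$. For a path of duration $t$, let $\Theta=\int_0^t\rho_a(X_{t'})dt'$. Let $J$ be the value at time $t$ of the solution of $\dot J=A_a(X)J$, $J(0)=1$. Write the powers of $(P+\kappa)^{-1}$ as Laplace transforms of $e^{-tP}$ and apply the Feynman–Kac formula. On $\operatorname{Re}\zeta=C_0$ this gives

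$$-\log F(s)=\int\frac{\vartheta(t)}t\,e^{-s\Theta}\operatorname{tr}J\,d\mu,\qquad\vartheta(t)=e^{-\kappa t}\sum_{n\ge k}\frac{(\kappa t)^n}{n!}. \tag{24}$$

The integral converges absolutely, because $\vartheta\le\min(1,Ct^2)$ and, by (12),

$$|e^{-s\Theta}\operatorname{tr}J|\le3\exp\Big(-t-\tfrac12Y^3\!\int_0^t\chi(X_{t'})\,dt'\Big). \tag{25}$$

Insert (24) into (21). For a large constant $C_1$, the paths with $t>C_1L$ contribute $O(1)$. For the others $\operatorname{Im}\Theta=o(1)$, and we may extend the $\zeta$ integral to the whole line at negligible cost. Thus

$$I(b)=\int_{t\le C_1L}\frac{\vartheta(t)}{t\sqrt{4\pi}}\,e^{-i\omega\Theta-(T-\Theta)^2/4}\operatorname{tr}J\,d\mu+O(1). \tag{26}$$

Three classes of paths contribute negligibly to (26).

- Paths with $t\le3$ are suppressed by the Gaussian factor.
- Call a path *irregular* if it departs from the orbit of $X_j$ by more than $\ell_0$ during some interval $[j,j+1]\cap[0,t]$. The irregular paths with $t>3$ have negligible measure: use (23) on that interval and $q\le C\eta^{-3/2}$ on the rest of the loop.
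- Regular paths with $t>3$ that leave $U$ have $\int\chi\ge c$. They are suppressed by (25).

By (iv), each remaining path lies within $\ell$ of a unique cycle $p$ of $\mathcal K$, and $|t-T_p|\le\ell$. Let $m_p(b)$ be the measure of the remaining paths that belong to $p$. It does not depend on $\omega$ or $a$.

On these paths $\chi=0$, so $\Theta=t$. Near $\mathcal K$ we also have $A_a=(u\cdot\nabla H_a+H_aDu)H_a^{-1}$. Along an exact orbit, therefore, $J=H_a(\varphi^ty)\,D\varphi^t(y)\,H_a(y)^{-1}$, even for complex $a$. By (v), along the noisy path,

$$\operatorname{tr}J=(1+O(L\ell))\,(\Lambda_p+1+\Lambda_p^{-1}).$$

Since $0\le\vartheta'/\vartheta\le k/t$, we arrive at the trace formula

$$I(b)=\sum_pc_p(b)\,e^{-i\omega T_p}\big(1+O(\omega\ell)\big)+O(1), \tag{27}$$

$$c_p(b)=m_p(b)\,(\Lambda_p+1+\Lambda_p^{-1})\,\frac{\vartheta(T_p)}{T_p\sqrt{4\pi}}\,e^{-(T-T_p)^2/4}\ \ge0 .$$

## THE WEIGHT OF A CYCLE

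In the ideal theory of ref. 2, the stretching along a cycle almost exactly compensates for the escape from it. We show that noise preserves this balance:

$$m_p\Lambda_p\le\eta^{-o(1)}\ \text{ for all }p,\qquad m_p\Lambda_p\ge\eta^{o(1)}\ \text{ if }|T_p-T|\le1 . \tag{28}$$

All the cycles concerned have $\Lambda_p\le\eta^{-C}$, so negligible errors in $m_p$ do not matter.

For the upper bound, mark $O(L/\ell)$ points $y$ on $p$ at time intervals $\ell$, and let $n=\lfloor T_p\rfloor-2$. Any path counted in $m_p$ satisfies, for some marked $y$,

$$|X_j-\varphi^jy|\le C\ell,\qquad j=0,\dots,n. \tag{29}$$

Fix a realization of the stochastic flow whose first $n$ unit-time maps are within $\ell_0$ of $\varphi^1$ in $C^1$. The other realizations have negligible probability. Suppose that two initial points obey (29) and differ by a vector $\xi\in E^u(y)$. Their separation evolves by matrices $D\varphi^1(\varphi^jy)+O(\ell)$. By (v), its final length is at least $\frac12\Lambda(y,n)|\xi|$, so $|\xi|\le C\ell/\Lambda_p$.

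The initial points obeying (29) thus have volume at most $C\ell^3/\Lambda_p$. The density for closing the loop in the remaining time is at most $C\eta^{-3/2}$, and $t$ ranges over an interval of length $2\ell$. Summing over $y$ gives $m_p\le CL\ell^3\eta^{-3/2}/\Lambda_p$, which is the upper bound.

For the lower bound, fix a long time $t_0$. Start the diffusion at $y+\sqrt\eta\,\xi$, with $y\in\mathcal K$ and $|\xi|\le1$. As $\eta\to0$, the variable $(X_{t_0}-\varphi^{t_0}y)/\sqrt\eta$ converges in law,$^{20}$ uniformly in $y,\xi,b$, to a Gaussian. Its mean is $N_0\xi$ and its covariance is

$$\Sigma=2\int_0^{t_0}N_t\,G_b(\varphi^ty)\,N_t^T\,dt,\qquad N_t=D\varphi^{t_0-t}(\varphi^ty).$$

The first and last units of time give $\Sigma\ge c(1+N_0N_0^T)$. The variances of the unstable, neutral and stable components are at most $C\Lambda(y,t_0)^2$, $Ct_0$ and $C$. Hence $\det\Sigma\le Ct_0\Lambda(y,t_0)^2$. These constants do not depend on $t_0$. For small $\eta$, the probability of arriving within $\sqrt\eta$ of $\varphi^{t_0}y$ is therefore at least $c/(\sqrt{t_0}\,\Lambda(y,t_0))$.

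Apply this $\lfloor T_p/t_0\rfloor-1$ times along $p$, using the Markov property. If $|t-T_p|\le\sqrt\eta$, the lower bound in (22) closes the loop with density at least $c(t_0)\eta^{-3/2}$. The starting points fill a tube of volume at least $c\eta$, and the durations fill an interval of length $2\sqrt\eta$. Apart from the irregular ones, all these loops belong to $p$. Consequently

$$m_p\Lambda_p\ge c(t_0)\,\big(c/\sqrt{t_0}\big)^{T_p/t_0}.$$

Since $T_p=O(L)$ and $t_0$ may be taken arbitrarily large, (28) follows.

Finally, $k\ll T$, so $\vartheta(T_p)\to1$ when $|T_p-T|\le1$. From (28), (iii) and the choice of $T$ we obtain

$$\sum_pc_p\le\eta^{-1/8-o(1)},\qquad\sum_pc_p^2\ge\eta^{-1/8+o(1)}. \tag{30}$$

## ZEROS AT HIGH FREQUENCY

Because $\omega\ell\le\eta^{1/8-o(1)}$, the total error in (27) is at most $\eta^{-o(1)}$. In particular, $|I(b)|\le\eta^{-1/8-o(1)}$ for real $b$. We need $I$ at the complex value $b=a$.

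Apply the two-constants theorem$^{21}$ in each half of the disk $|b|<3a_*$. At points with $|\operatorname{Re}b|\le2a_*$ and $|\operatorname{Im}b|\le1/L$, the semicircle has harmonic measure $O(1/L)$. The bound $\eta^{-C}$ on it costs only a constant factor, so the bound for real $b$ holds at these points too. Cauchy's estimate then gives $|I'(b)|\le\eta^{-1/8-o(1)}$ within $1/2L$ of $[-a_*,a_*]$.

Divide $[-a_*,a_*]$ into intervals of length between $\eta^{1/10}$ and $2\eta^{1/10}$. Fix one of them, $\mathcal I$, with midpoint $a_0$. For $\alpha\in\mathcal I$ we have $|a-a_0|\le2\eta^{1/10}$, and so

$$|I(a)-S(\omega)|\le\eta^{-1/40-o(1)},\qquad S(\omega)=\sum_pc_p(a_0)\,e^{-i\omega T_p}. \tag{31}$$

We next find many well-separated frequencies at which $S$ is large. Its mean square against a centered Gaussian of width $\Omega$ is

$$Q(\Omega)=\int|S(\omega)|^2\,\frac{e^{-\omega^2/2\Omega^2}}{\Omega\sqrt{2\pi}}\,d\omega=\sum_{p,p'}c_pc_{p'}\,e^{-\Omega^2(T_p-T_{p'})^2/2}.$$

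The weights are nonnegative. So $Q$ is nonincreasing, and by (30) it lies between $\eta^{-1/8+o(1)}$ and $\eta^{-1/4-o(1)}$.

Put $\Omega_j=\eta^{-1/8}Y^{10j}$ for $0\le j\le\sqrt L/40$, so that $\Omega_j\le\eta^{-3/8}$. Call $j\ge1$ *good* if $Q(\Omega_{j-1})\le Y^8Q(\Omega_j)$. The bounds on $Q$ allow at most $(1/64+o(1))\sqrt L$ indices to fail this test, so at least $c\sqrt L$ are good.

For a good $j$, the frequencies $|\omega|\le\Omega_{j-1}$ contribute at most

$$2Y^{-10}Q(\Omega_{j-1})\le2Y^{-2}Q(\Omega_j)$$

to $Q(\Omega_j)$. Those with $|\omega|\ge L\Omega_j$ contribute negligibly. Since $|S|$ is even, some $\omega\in[\Omega_{j-1},L\Omega_j]$ has $|S(\omega)|^2\ge Q(\Omega_j)/2$. Keeping every third good index, we obtain frequencies $\omega_1,\dots,\omega_n$ in the range (10) with

$$n\ge c\sqrt L,\qquad\omega_{j+1}\ge Y^{10}\omega_j,\qquad|S(\omega_j)|\ge\eta^{-1/16+o(1)}. \tag{32}$$

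We claim that *for each of these frequencies and every $\alpha\in\mathcal I$, the operator $P(i\omega+\zeta,a,a)$ has a kernel for some $\zeta$ with*

$$\operatorname{Re}\zeta>h/3,\qquad|\operatorname{Im}\zeta|\le2L. \tag{33}$$

Suppose not. Then $\log F$, with $b=a$, continues holomorphically to the part of (11) where $\operatorname{Re}\zeta>h/3$. Apply the Borel–Carathéodory inequality in disks of radius $C_0-h/3$ centered on the contour in (21). By (20),

$$|\log F|\le\eta^{-1/50-o(1)}\quad\text{for}\quad h/3+1/L\le\operatorname{Re}\zeta\le C_0,\ \ |\operatorname{Im}\zeta|\le L .$$

Move the contour to $\operatorname{Re}\zeta=h/3+1/L$. The horizontal pieces are negligible, and $e^{hT/3}\le\eta^{-1/24}$. Hence

$$|I(a)|\le\eta^{-1/50-1/24-o(1)}.$$

But $1/50+1/24<1/16$, so this contradicts (31) and (32). The claim is proved.

## DYNAMOS FOR COMPLEX VS. REAL FLOWS

It remains to carry the growth back to real $a$. Fix one frequency $\omega$ from (32), and now let $a$ range over

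$$|\operatorname{Re}a|<2a_*,\qquad-Y^4/\omega<\operatorname{Im}a<1/\omega. \tag{34}$$

The values of $s$ for which $P(s,a,a)$ has a kernel are the eigenvalues of $-\rho_a^{-1}P(0,a,a)$. These operators form a holomorphic family with common domain $H^2$ and compact resolvent. Consider the eigenvalues $s=i\omega+\zeta$ in the window $\operatorname{Re}\zeta>0$, $|\operatorname{Im}\zeta|<L^2$. Here $\operatorname{Re}(s\rho_a)\ge\frac12\operatorname{Re}\zeta-2$, so the energy identity gives $\operatorname{Re}\zeta\le C$. Define

$$\Gamma(a)=\max\Big\{0,\ \max_\zeta\operatorname{Re}\big(\zeta+\zeta^2/L^3\big)-0.3h\Big\}, \tag{35}$$

where the inner maximum is over the eigenvalues in the window. If there are none, set $\Gamma=0$. Then $0\le\Gamma\le C_2$ for a constant $C_2$.

The function $\Gamma$ is continuous and subharmonic on (34). To see this, note that eigenvalues near the edges of the window give negative values in (35) and play no part. Near any given $a$, the eigenvalues that matter are those of a finite holomorphic matrix $\mathsf M(a)$, obtained by Riesz projection.$^{22}$ For these, the inner maximum is the logarithm of the spectral radius of $\exp(\mathsf M+\mathsf M^2/L^3)$. It is subharmonic by Vesentini's theorem.$^{21}$

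For small $\eta$, the definition and (33) give

$$\gamma(u_a,\eta)>h/4\quad\text{if $a$ is real and }\Gamma(a)>0, \tag{36}$$

$$\Gamma(\alpha-id)\ge h/40\quad\text{for }\alpha\in\mathcal I,\qquad d=Y^3/\omega. \tag{37}$$

Consider the lower half-disk with center $\alpha$ and radius $Kd$, where $K$ is a constant. Seen from $\alpha-id$, its arc has harmonic measure $O(1/K)$. On its diameter, harmonic measure is dominated by the Poisson kernel of the half-plane. Thus

$$\frac h{40}\le\frac{CC_2}K+\frac1{\pi d}\int_{\alpha-Kd}^{\alpha+Kd}\Gamma(a)\,da . \tag{38}$$

Fix $K$ so that the first term on the right is at most $h/80$. Each frequency now makes a definite fraction of the real flows into dynamos. We show that different frequencies do so almost independently.

Write $\Gamma_j$ for the function belonging to $\omega_j$. Divide $\mathcal I$ dyadically into cells of length $r_j$ between $2KY^3/\omega_j$ and $4KY^3/\omega_j$. Let $\mathsf E_j$ denote averaging over these cells. The partitions are nested, and (38) gives

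$$\mathsf E_j\Gamma_j\ge c_1>0\quad\text{on }\mathcal I. \tag{39}$$

On the other hand, $\Gamma_j$ is nearly constant on most cells of the next partition. A nonnegative subharmonic function satisfies Caccioppoli's inequality, $\int f^2|\nabla\Gamma|^2\le4\int\Gamma^2|\nabla f|^2$, for every cutoff function $f$. Taking $f$ to vary on the scale $1/\omega_j$, we get

$$\int_{\mathcal I\times(-1/2\omega_j,\,0)}|\nabla\Gamma_j|^2\le C\omega_j|\mathcal I|.$$

Apply the trace and Poincaré inequalities in the squares of side $r_{j+1}$ that lie below the cells, and sum. The result is

$$\frac1{|\mathcal I|}\int_{\mathcal I}|\Gamma_j-\mathsf E_{j+1}\Gamma_j|^2\,da\le Cr_{j+1}\omega_j\le CY^{-7}. \tag{40}$$

By (36), all the $\Gamma_j$ vanish wherever $\gamma(u_a,\eta)\le h/4$. The fraction of $\mathcal I$ on which this happens is therefore at most

$$\frac1{|\mathcal I|}\int_{\mathcal I}\prod_{j<n}\Big(1-\frac{\Gamma_j}{C_2}\Big)da\ \le\ \frac1{|\mathcal I|}\int_{\mathcal I}\prod_{j<n}\Big(1-\frac{\mathsf E_{j+1}\Gamma_j}{C_2}\Big)da+CnY^{-7/2}.$$

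Here we used (40) and the fact that every factor lies in $[0,1]$. In the last product, the factors before the $j$-th are constant on the cells of length $r_j$. We may therefore average out the factors one at a time, beginning with the last. By (39), the fraction is at most

$$(1-c_1/C_2)^{n-1}+CnY^{-7/2}\le e^{-c\sqrt L}.$$

Summing over the intervals $\mathcal I$ and recalling that $h/4>h_*/500$, we obtain (3). This proves the theorem.

For the corollaries, note that isolated eigenvalues persist under small perturbations. So for any $\nu>0$, the condition $\gamma(u,\eta)>\nu$ is open in $(u,\eta)$. The right side of (3) is integrable against $d\eta/\eta$ near zero, and Corollary A follows from Fubini's theorem.

For Corollary B, take a rational $\nu>0$ and an integer $m\ge1$. Let $\mathcal C_{\nu,m}$ be the set of smooth solenoidal fields with $\gamma(u,\eta)\le\nu$ for all $\eta<1/m$. It is closed, so its boundary is nowhere dense. A field that violates the first inequality in (4) lies in some $\mathcal C_{\nu,m}$ with $\nu<h_*(u)/500$. By (3), there are arbitrarily small $a$ for which $u_a$ lies outside that set. Every such field therefore belongs to one of countably many nowhere dense boundaries. The second inequality in (4) is (2).

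## CONCLUSIONS

Every smooth, steady, incompressible chaotic flow on the torus can be retimed, by an arbitrarily small smooth amount, so that it amplifies magnetic field at a rate independent of the diffusivity, apart from a set of diffusivities of finite logarithmic measure. The rate is at least a universal fraction of the entropy carried by the horseshoes of the original flow. We have not tried to optimize that fraction. No assumption is made on the motion outside one horseshoe. The growing modes that we find oscillate rapidly, with frequencies between roughly $\eta^{-1/8}$ and $\eta^{-3/8}$.

Some perturbation is unavoidable. A flow whose vertical velocity is constant can be chaotic, yet Zeldovich's planar argument$^{23}$ excludes growth: the vertical field is a passive scalar, and when it vanishes, so is the flux function of the horizontal field. This is a diffusive counterpart of the degeneracy found in ref. 2 for constant return times. Our result shows that the retiming (8) removes the obstruction for almost every $a$.

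The exceptional diffusivities remain. Subharmonicity limits the size of the set on which the rest of the flow can cancel the horseshoe, but it does not show that the set is empty. Whether such windows of $\eta$ really persist down to zero for typical flows is left open.
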